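# Random walks in cones with dependent increments

Claude

*Autonomous unpublished manuscript*

**Abstract.** We extend the Denisov–Wachtel theory of random walks in cones to weakly dependent increments, in every dimension and for every convex cone. We construct the harmonic function, find the exact tail of the exit time, and prove the conditioned central and local limit theorems. The results cover affine recursions, products of random matrices and finite-state Markov additive processes. As an application we prove the conjecture of Fusy, Narmanli and Schaeffer on the numbers of corner polyhedra and 3-connected Schnyder labelings.

## 1. Introduction

Let $Z_n$ be a centred walk started at $x$, and let $\tau$ be its exit time from a cone $K\subset\mathbb R^d$. For independent, identically distributed steps, Denisov and Wachtel [DW] proved
$$P(\tau>n)\sim \kappa V(x)n^{-p/2},\qquad P(Z_n=y,\ \tau>n)\sim cV(x)V^*(y)n^{-p-d/2}. \tag{1}$$
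The second formula concerns lattice walks. Its non-lattice version is due to Pham, Peigné and Son [PPS].

Grama, Lauvergnat and Le Page [GLL1] proved the first formula, and the conditioned limit law, for sums of an affine recursion on the half-line. The general problem behind their paper is to establish (1) without independence. The best previous results known to me are the following.

* **On the half-line**, the first formula holds for products of random matrices [GLP] and under a spectral gap assumption [GLL2]. The local formula has been proved model by model: for finite Markov chains [GLL3], hyperbolic systems [GQX1] and linear groups [GQX2]; see also [PP]. The main obstacle in [GQX2] is that the steps of the reversed walk depend on their whole future.
* **In higher dimensions**, Varopoulos [Va] obtained upper and lower bounds for certain Markov chains. Denisov and Zhang [DZ] obtained the tail asymptotics under pointwise assumptions on the conditional mean and covariance of each step. Padhi [Pa] gives a local theorem for a particular class of run-modulated tandem walks. The lack of a general theorem, even for two modulating states, is the obstacle identified in [FNS].

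We prove both formulas in all dimensions under one weak dependence hypothesis. To my knowledge this is the first general theorem of its kind for cones. The local theorem appears to be new even for the one-dimensional walk of [GLL1].

The proof uses no martingale approximation and no transfer operator. We compare the killed walk with killed Brownian motion from one time scale to the next, with errors that are small *relative to the surviving mass*. Dependence on the future is handled by making the killing a Lipschitz function of the path.

Several ideas have precedents. Iteration over scales appears in [Va, DW, GLL1]. Averaging over the starting point appears in [GQX1, GQX2], and shifting the cone in [PPS]. The three-block decomposition in Section 6 follows [DW]. The conditioning on separating blocks in Section 5 follows Jirak [J].

## 2. Results

### The cone

Let $K=\{g>0\}$, where $g:\mathbb R^d\to\mathbb R$ is 1-Lipschitz and positively homogeneous, and $g(z+sv)=g(z)+s$ for a fixed vector $v$. These are the cones lying above a Lipschitz graph. They include every nonempty open convex cone $K\ne\mathbb R^d$: choose $v$ with $\overline B(v,1)\subset K$ and put $g(z)=\sup\{s:z-sv\in K\}$.

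Let $\lambda_1$ be the first Dirichlet eigenvalue of $K\cap\mathbb S^{d-1}$, and $m_1>0$ its $L^2$-normalised eigenfunction. Define $p>0$ by $p(p+d-2)=\lambda_1$. Put $u(z)=|z|^pm_1(z/|z|)$ on $K$ and $u=0$ elsewhere. For $K=(0,\infty)$ put $p=1$ and $u(z)=z^+$. Set
$$c_K=\Big(\int u(z)^2e^{-|z|^2/2}dz\Big)^{-1},\qquad h(z)=c_Ku(z)e^{-|z|^2/2},\qquad \kappa=\int h .$$

### The walk

Let $(\varepsilon_k)_{k\in\mathbb Z}$ be i.i.d., realised as the coordinates of a product space with shift $\theta$. For $I\subset\mathbb Z$, let $E_I$ be the conditional expectation given $(\varepsilon_i)_{i\in I}$. Call a sequence *negligible* if it is $O(n^{-a})$ for every $a$. Fix a negligible non-increasing sequence $\rho$ and a number
$$q>\max(2,p).$$

**(H1)** The stationary sequence $\xi_k=\xi_0\circ\theta^k\in L^q$ takes values in $\mathbb R^d$, is centred, and satisfies $\|\xi_0-E_{[-m,m]}\xi_0\|_q\le\rho(m)$. Its sums $S_n=\xi_1+\dots+\xi_n$ satisfy $\operatorname{Cov}(S_n)/n\to \mathrm{Id}$.

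**(H2)** $Z_n=x+\zeta_1+\dots+\zeta_n$, where the $\zeta_k$ do not depend on $x$ and, for some $M\ge1$,
$$\|\zeta_k-\xi_k\|_q\le M\rho(k),\qquad \|\zeta_k-E_{\le k+m}\zeta_k\|_q\le M\rho(m).$$

The basic case is $\zeta=\xi$. The extra freedom covers Markov chains started from a fixed state. An invertible limiting covariance $\Sigma$ is reduced to the identity by applying $\Sigma^{-1/2}$ to the walk and the cone. Then $p$ refers to the transformed cone.

Let $\tau=\inf\{k\ge1:Z_k\notin K\}$. The walk is *adapted* if each $\zeta_k$ depends only on $(\varepsilon_i)_{i\le k}$. It is *lattice* if all $\xi_k$ and $\zeta_k$ lie in a fixed lattice $\Lambda$. In these two cases every $x$ is called *regular*.

In general, put $\overline V(x)=\limsup n^{p/2}P(\tau>n)$, and call $x$ regular if $s\mapsto\overline V(x+sv)$ is continuous at $0$. This function is monotone, and finite by (a) below. So almost every $x$ is regular.

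Throughout, $G$ is a random variable with $0\le G\le1$ and $\|G-E_{[-m,m]}G\|_1\le\rho(m)$. The main case is $G=1$.

**Theorem 1.** Assume (H1) and (H2). There is $\delta>0$ such that the following hold.

(a) $n^{p/2}P(\tau>n)+E[u(Z_n);\tau>n]\le C(M+|x|)^p$, with $C$ independent of $n$, $x$ and $M$.

(b) For regular $x$, the limit $V_G(x)=\lim E[G\,u(Z_n);\tau>n]$ exists. For every bounded Lipschitz $f$,
$$n^{p/2}E\big[G f(Z_n/\sqrt n);\tau>n\big]\to V_G(x)\int fh .$$
For adapted or lattice walks the error is $O(n^{-\delta})$.

(c) $V_G(x)=E[G]\,u(x)+O(|x|^{p-\delta})$ as $|x|\to\infty$.

Write $V=V_1$. By (c), $V$ is positive far enough along any ray in $K$. Wherever $V(x)>0$, we get $P(\tau>n)\sim\kappa V(x)n^{-p/2}$, and the law of $Z_n/\sqrt n$ given $\tau>n$ converges to the law with density $h/\kappa$.

The local theorem needs two more objects. The *reversed walk* is $y+S_k^*$, where
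$$S_k^*=-\xi_0-\xi_{-1}-\dots-\xi_{1-k}.$$
It satisfies (H1) and (H2) for the i.i.d. sequence $\varepsilon_k^*=\varepsilon_{1-k}$. Let $V_G^*(y)$ be the function that Theorem 1 assigns to it.

Next, let $\varepsilon'$ be an independent copy of $\varepsilon$. For finite $I$, let $\varepsilon^I$ be $\varepsilon$ with its coordinates in $I$ replaced by those of $\varepsilon'$. Put
$$\Delta_I=\sum_{k\in\mathbb Z}\big(\xi_k(\varepsilon)-\xi_k(\varepsilon^I)\big).$$
The series converges absolutely in $L^q$. Let $\Gamma$ be the smallest closed subgroup of $\mathbb R^d$ that contains $\Delta_{\{0\}}$ almost surely. For independent steps, $\Gamma=\mathbb R^d$ is the usual non-lattice condition.

**Theorem 2.** Assume (H1) and (H2), and let $x$ be regular. Write $G_n=G\circ\theta^n$.

(a) Suppose $\Gamma=\mathbb R^d$. Let $\varphi$ be bounded, Borel, compactly supported and continuous almost everywhere. Then
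$$n^{p+d/2}E[G_n\varphi(Z_n);\tau>n]\to c_KV(x)\int_K\varphi(y)V_G^*(y)\,dy. \tag{2}$$
Moreover, uniformly in $y\in\mathbb R^d$,
$$n^{(p+d)/2}E[G_n\varphi(Z_n-y);\tau>n]=V(x)E[G]\,h(y/\sqrt n)\int\varphi+o(1). \tag{3}$$

(b) Suppose the walk is lattice. Then $\Gamma$ is a full-rank lattice; let $|\Gamma|$ be its covolume. Put $e_n(y)=P(G_n\neq0,\ Z_n\notin y+\Gamma)$. For fixed $y\in K$,
$$E[G_n;Z_n=y,\tau>n]=|\Gamma|\,\frac{c_KV(x)V_G^*(y)+o(1)}{n^{p+d/2}}+O(e_n(y)). \tag{4}$$
Uniformly in $y$, the left side also equals
$$|\Gamma|\,\frac{V(x)E[G]\,h(y/\sqrt n)+o(1)}{n^{(p+d)/2}}+O(e_n(y)). \tag{5}$$

The term $e_n(y)$ only accounts for periodicity. It vanishes if $\Gamma=\Lambda$ and $y\in x+\Lambda$.

**Corollary 3.** The following Markov walks are adapted. If the limiting covariance is invertible, they satisfy (H1) and (H2) after normalisation, from every initial state.

(a) *Affine recursions.* Here $\zeta_n=X_n=A_nX_{n-1}+b_n\in\mathbb R^d$, where $(A_n,b_n)$ are i.i.d. in $L^q$, $Eb_1=0$, and $E\|A_k\cdots A_1\|^q<1$ for some $k$. If $d=1$, $A_1$ is non-constant and $P(A_1=0)=0$, then $\Gamma=\mathbb R$.

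(b) *Products of random matrices.* Let $A_n$ be i.i.d. in $SL_{d+1}(\mathbb R)$, with $E\|A_1\|^s<\infty$ for some $s>0$, and with support generating a Zariski dense semigroup. Here $Z_n=x+\sigma(A_n\cdots A_1,X_0)-n\lambda$, where $\sigma$ is the Iwasawa cocycle, $X_0$ is a full flag and $\lambda$ is the Lyapunov vector. The covariance is always invertible, and $\Gamma=\mathbb R^d$.

(c) *Markov additive processes* driven by a finite, irreducible, aperiodic chain, with zero drift and steps in $L^q$.

In each case $V$, as a function of state and position, is harmonic for the killed chain.

For example, consider the walk of [GLL1] under Condition 1 of that paper, with a non-constant multiplier that is almost surely non-zero. Formula (2) gives the limit of $n^{3/2}P(Z_n\in I,\ \tau>n)$ for every bounded interval $I$.

**Corollary 4** (conjectured in [FNS]). Let $p_n$ count polyhedral orientations (corner polyhedra) with $n$ inner vertices, and let $s_n$ count 3-connected Schnyder labelings with $n$ inner faces. There are $c,c'>0$ such that
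$$p_n\sim c\,(9/2)^n n^{-1-\pi/\arccos(9/16)},\qquad s_n\sim c'(16/3)^n n^{-1-\pi/\arccos(22/27)} .$$

As noted in [FNS], it follows that neither generating series is D-finite.

*Scope.* For independent steps and $p>2$, [DW] also allows $q=p$, which we do not. Our hypothesis is not claimed to contain the abstract spectral gap hypothesis of [GLL2]. The local theorem is not proved for mixed groups such as $\Gamma=\mathbb Z\times\mathbb R$.

## 3. Preliminaries

Fix $r$ with $\max(2,p)<r<q$. The exponent $\delta>0$ may decrease from line to line. Let $B$ be a standard Brownian motion, and define
$$H_z=\min_{0\le t\le1}g(z+B_t),\qquad Tf(z)=E[f(z+B_1);H_z>0].$$

**Lemma 5.** We have $Tu=u$. There is $0<\beta\le\min(1,r-p)$ such that $T1$ is $\beta$-Hölder on $\mathbb R^d$, $u$ is $\beta$-Hölder on bounded sets, and
$$\Big|Tf(z)-u(z)\int fh\Big|\le C\|f\|_\infty|z|^{p+\beta}\qquad(z\in\mathbb R^d). \tag{6}$$

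*Proof.* The function $u$ is harmonic in $K$, vanishes on $\partial K$ and has polynomial growth. Hence $u(z+B_t)$, stopped at $\partial K$, is a martingale, and $Tu=u$.

The cone satisfies a uniform exterior cone condition. The standard boundary estimate therefore bounds $T1$, and $u$ on bounded sets, by a constant times a positive power of the distance to $K^c$. Together with interior gradient estimates, this gives Hölder continuity.

Inequality (6) is trivial for $|z|\ge1$ and for $z\notin K$. For $d\ge2$, the kernel of $T$ is [BS, Lemma 1]
$$e^{-(|z|^2+|y|^2)/2}\,a^{1-d/2}\sum_{j\ge1}I_{p_j+d/2-1}(a)\,m_j(z/|z|)\,m_j(y/|y|),\qquad a=|z||y| .$$
Here $(\lambda_j,m_j)$ are the Dirichlet eigenpairs and $p_j(p_j+d-2)=\lambda_j$, so $p_2>p_1=p$. Comparison with the whole sphere gives $\|m_j\|_\infty\le C\lambda_j^{(d-1)/4}$ and $\lambda_j\ge cj^{2/(d-1)}$. The Bessel function satisfies $1\le \nu!\,(2/a)^\nu I_\nu(a)\le e^a$. So for $\beta\le\min(1,p_2-p)$ the kernel equals
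$$e^{-(|z|^2+|y|^2)/2}\big(c_Ku(z)u(y)+O(a^{p+\beta}e^{Ca})\big).$$
For $d=1$ this follows from the reflection principle. Integrating in $y$ gives (6). ∎

Let $\|f\|$ be the sum of $\|f\|_\infty$ and the $\beta$-Hölder seminorm. Since $P(H_z>a)=T1(z-av)$ and $|H_z-H_{z'}|\le|z-z'|$, Lemma 5 gives
$$\sup_zP(|H_z|\le\eta)\le C\eta^\beta,\qquad \|Tf\|\le C\|f\|. \tag{7}$$

**Lemma 6.** For every finite $J\subset\mathbb Z$,
$$\Big\|\max_k\Big|\sum_{j\in J,\,j\le k}\xi_j\Big|\Big\|_q\le C|J|^{1/2}. \tag{8}$$
There is $\delta_0\in(0,1/4)$ such that, for each $n$, one can couple $S$ and $B$ with
$$\Big\|\sup_{t\le n}|S_{\lceil t\rceil}-B_t|\Big\|_q\le Cn^{1/2-\delta_0}.$$

*Proof.* Write $\xi_0=\sum_{m\ge0}D_m$, where $D_0=E_{\{0\}}\xi_0$ and $D_m=E_{[-m,m]}\xi_0-E_{[1-m,m-1]}\xi_0$. The shifts of $D_m$ split into $2m+1$ centred i.i.d. sequences, and $\sum_m(2m+1)\|D_m\|_q<\infty$. The inequalities of Doob and Marcinkiewicz–Zygmund give (8). Also $\operatorname{Cov}(\xi_0,\xi_k)$ is negligible, so $\operatorname{Cov}S_n=n\,\mathrm{Id}+O(1)$.

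We use [GZ, Theorem 4]: centred i.i.d. vectors $Y_1,\dots,Y_N$ with identity covariance can be coupled with independent standard Gaussian vectors so that the maximal distance between the partial sums has $L^q$ norm at most $C_{q,d}N^{1/q}\|Y_1\|_q$.

Put $m=\lfloor n^{1/4}\rfloor$ and $\ell=\lfloor n^{1/2}\rfloor$. Cut $[1,n]$ into blocks of length $\ell$ and delete the last $2m$ terms of each block. By (8), this costs $O(n^{3/8})$ in $L^q$. Replace each remaining $\xi_k$ by $E_{[k-m,k+m]}\xi_k$, at negligible cost.

The sums over complete blocks are now i.i.d. They have $L^q$ norm $O(\sqrt\ell)$ and covariance $\ell(\mathrm{Id}+O(m/\ell))$. The Gaussian coupling costs $O((n/\ell)^{1/q}\sqrt\ell)$, and so do the oscillations of $S$ and $B$ inside blocks. Correcting the covariance costs $O(\sqrt n\,m/\ell)$. Since $q>2$, all costs are $O(n^{1/2-\delta_0})$. ∎

We often use the following elementary fact. If $F'$ depends only on $(\varepsilon_i)_{i\in I}$, then
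$$\|F-E_IF\|_a\le2\|F-F'\|_a\qquad(a\ge1). \tag{9}$$

### Weights

Let $\chi$ be non-decreasing, equal to $0$ on $(-\infty,-1]$ and to $1$ on $[1,\infty)$. Define the non-increasing sequence
$$w_0=G,\qquad w_n=G\,\chi\big(\min_{1\le k\le n}g(Z_k)\big).$$
The choice $\chi=1_{(0,\infty)}$ gives $w_n=G1_{\{\tau>n\}}$. Call the weight *admissible* if the walk is adapted, or the walk is lattice, or $\chi$ is Lipschitz. For an admissible weight,
$$\|w_n-E_{\le n+m}w_n\|_1+\|Z_n-E_{\le n+m}Z_n\|_q\le CM(n+1)\rho(m). \tag{10}$$

This is clear in the adapted case. In the other two cases, $\chi(\min_k g(Z_k))$ is a function of $(\zeta_1,\dots,\zeta_n)$ that is Lipschitz for the $\ell^1$ norm, uniformly in $n$ and $x$. On a lattice this holds because every bounded function is Lipschitz, and it extends to a Lipschitz function on the whole space. Then (9) and (H2) give (10).

## 4. Proof of Theorem 1

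Fix an admissible weight. Unless stated otherwise, constants in this section do not depend on $x$ or $M$.

**Lemma 7 (one step).** Let $M^2\le n\le N/2$ and $s=N-n$. Then
$$\big|E[w_Nf(Z_N/\sqrt s)]-E[w_nTf(Z_n/\sqrt s)]\big|\le C\|f\|N^{-\delta}\big(Ew_n+N^{-p/2}\big).$$
The same holds for all $0\le n\le N/2$ if $C$ may depend on $M$.

*Proof.* We may assume that $N$ is large. Choose $\gamma>0$ with $2\gamma\le\delta_0$ and $(2q+1)\gamma\le(q-p)/2$. Put $m=\lceil N^\gamma\rceil$, $\eta=N^{-\gamma}$, and
$$\hat w=E_{\le n+m}w_n,\qquad \hat Z=E_{\le n+m}Z_n,\qquad Y_k=\sum_{j=n+1}^{n+k}E_{>n+m}\xi_j .$$
By (10), $\|w_n-\hat w\|_1$ and $\|Z_n-\hat Z\|_q$ are negligible in $N$. The process $Y$ is independent of $(\hat w,\hat Z)$.

Bounding the first $2m$ terms trivially and the others by (H1), we get
$$\sum_{j=n+1}^N\|\xi_j-E_{>n+m}\xi_j\|_q\le Cm.$$
Also $\sum_{j>n}\|\zeta_j-\xi_j\|_q\le M\sum_{j>n}\rho(j)\le C$. Hence the event
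$$\Omega_1=\Big\{\max_{0\le k\le s}|Z_{n+k}-\hat Z-Y_k|>\eta\sqrt s\Big\}$$
has probability at most $C(m/(\eta\sqrt s))^q\le C\eta N^{-p/2}$.

By Lemma 6, we can couple $Y$ with a Brownian motion $B$, keeping $(Y,B)$ independent of $(\hat w,\hat Z)$, so that
$$\Omega_2=\Big\{\sup_{t\le s}|Y_{\lceil t\rceil}-B_t|>\eta\sqrt s\Big\}$$
has probability at most $CN^{\gamma-\delta_0}\le C\eta$.

Let $H=s^{-1/2}\min_{t\le s}g(\hat Z+B_t)$ and $\Omega_3=\{|H|\le3\eta\}$. By (7), the conditional probability of $\Omega_3$ given $(\hat w,\hat Z)$ is at most $C\eta^\beta$. Replacing $w_n$ by $\hat w$, we obtain
$$E[w_n;\Omega_1\cup\Omega_2\cup\Omega_3]\le C\eta^\beta(Ew_n+N^{-p/2}).$$

Outside these events there are two possibilities.

* If $H>3\eta$, then $g(Z_k)\ge\eta\sqrt s\ge1$ for all $n<k\le N$, so $w_N=w_n$.
* If $H<-3\eta$, then $g(Z_k)\le-1$ for some such $k$, so $w_N=0$.

In both cases $w_N=w_n1_{\{H>0\}}$ and $|Z_N-\hat Z-B_s|\le2\eta\sqrt s$. So, up to the allowed error, $E[w_Nf(Z_N/\sqrt s)]$ equals
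$$E\big[\hat w\,1_{\{H>0\}}f((\hat Z+B_s)/\sqrt s)\big]=E[\hat w\,Tf(\hat Z/\sqrt s)].$$
By (7), replacing $(\hat w,\hat Z)$ by $(w_n,Z_n)$ on the right has negligible cost. ∎

Put
$$R=M+|x|,\qquad Q_n=R^p+\max_{1\le k\le n}k^{p/2}Ew_k,\qquad U_n=E[w_nu(Z_n)].$$

**Lemma 8 (moments).** For $n\ge R^2$, we have $E[w_n(1+|Z_n|/\sqrt n)^r]\le Cn^{-p/2}Q_n$.

*Proof.* Let $b_0=4\lceil R^2\rceil$. Write $Z_n=Z_{n\wedge b_0}+\sum_bD_b$, where $D_b=Z_{n\wedge2b}-Z_b$ and $b$ runs over the numbers $2^jb_0<n$, $j\ge0$. The first term has $r$-th moment at most $CR^r\le Cn^{(r-p)/2}Q_n$.

For $D_b$, use $w_n\le w_{b/2}$. Replace $w_{b/2}$ by $E_{\le3b/4}w_{b/2}$, and $D_b$ by $E_{>3b/4}(S_{n\wedge2b}-S_b)$. The two new variables are independent. Since $M\le\sqrt b$, the errors in $L^1$ and $L^q$ respectively are negligible in $b$, uniformly in $M$. As $r<q$, Hölder's inequality and (8) give
$$E[w_n|D_b|^r]\le Cb^{r/2}(Ew_{b/2}+b^{-p/2})\le Cb^{(r-p)/2}Q_n .$$
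Now apply Minkowski's inequality for the measure $w_n\,dP$. Since $r>p$, the resulting geometric sum is dominated by its last term. ∎

**Proposition 9.** We have $Q_n+U_n\le CR^p$, and $V_w=\lim U_n$ exists. For fixed $x$ and $M$,
$$n^{p/2}E[w_nf(Z_n/\sqrt n)]=V_w\int fh+O(\|f\|n^{-\delta}).$$
Moreover $|V_w-E[G]u(x)|\le C_MR^{p-\delta}$.

*Proof.* **Step 1: $U_n$ is almost conserved.** We show that
$$|U_N-U_n|\le Cn^{-\delta}Q_N\qquad(n\ge R^2,\ 2n\le N\le4n). \tag{11}$$
For $a\ge1$ let $u_a(z)=u(z)\min(1,(2-|z|/a)^+)$. By homogeneity, $\|u_a\|\le Ca^p$. Both $u-u_a$ and $T(u-u_a)=u-Tu_a$ lie between $0$ and $Ca^{p-r}(1+|z|)^r$.

Apply Lemma 7 to $u_a$ and Lemma 8 to these two remainders, and multiply by $s^{p/2}$. This gives
$$|U_N-U_n|\le C(a^pn^{-\delta}+a^{p-r})Q_N.$$
Taking $a=n^{\delta/r}$ proves (11), with a smaller $\delta$.

**Step 2: only $U_n$ is remembered.** We show that for $n\ge R^2$ and $N\ge2n$,
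$$\Big|N^{p/2}E[w_Nf(Z_N/\sqrt N)]-U_n\int fh\Big|\le C\|f\|Q_n\Big[\Big(\frac nN\Big)^{\beta/2}+N^{-\delta}\Big(\frac Nn\Big)^{p/2}\Big]. \tag{12}$$
With $s^{p/2}$ and $\sqrt s$ in place of $N^{p/2}$ and $\sqrt N$, this follows from Lemma 7, (6) and Lemma 8, because $p+\beta\le r$.

Apply that version to the function $f(\sqrt{s/N}\,\cdot)$. This changes $\int fh$ by $O(\|f\|(n/N)^\beta)$. Since $(N/s)^{p/2}=1+O(n/N)$, and $U_n\le CQ_n$ by Lemma 8, we get (12).

**Step 3: boundedness.** Let $n_0\ge R^2$ be an integer. For $k<2n_0$ we have $U_k\le CE|Z_k|^p\le Cn_0^{p/2}$. Given $n\ge n_0$, apply (11) along $n,\lfloor n/2\rfloor,\dots$ until this sequence enters $[n_0,2n_0)$. We obtain
$$U_n\le Cn_0^{p/2}+Cn_0^{-\delta}Q_n.$$
Let $L\ge2$ and $N\ge Ln_0$. Formula (12), with $f=1$ and $n=\lfloor N/L\rfloor$, gives
$$N^{p/2}Ew_N\le Cn_0^{p/2}+C\big(L^{-\beta/2}+L^{p/2}n_0^{-\delta}\big)Q_N .$$
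Choose $L$ large, and then $n_0=\lceil L'R^2\rceil$ with $L'$ large, so that the coefficient of $Q_N$ is at most $1/2$. Neither $L$ nor $L'$ depends on $R$. For $N<Ln_0$ use $w_N\le1$. Taking maxima gives $Q_N\le CR^p+Q_N/2$, so $Q_N\le CR^p$. The bound on $U_n$ follows.

**Step 4: convergence.** Summing (11) gives $|U_N-U_n|\le CR^pn^{-\delta}$ for all $N\ge2n\ge2R^2$. So $V_w$ exists and $|V_w-U_n|\le CR^pn^{-\delta}$. Taking $n=\lfloor N^{1-\gamma}\rfloor$ in (12), with $\gamma>0$ small, gives the limit formula and its rate.

Finally, repeat Step 1 with $n=0$ and $N=\lceil R^2\rceil$. Use the last sentence of Lemma 7, and use $\|Z_N\|_r+|x|\le C\sqrt N$ in place of Lemma 8. This gives $|U_N-U_0|\le C_MR^{p-\delta}$, and $U_0=E[G]u(x)$. ∎

*Proof of Theorem 1.* For adapted or lattice walks, take $\chi=1_{(0,\infty)}$ in Proposition 9.

In general, for $0<\omega\le1/2$, choose non-decreasing Lipschitz functions $\chi_\omega^\pm$ with
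$$1_{(2\omega,\infty)}\le\chi_\omega^-\le1_{(\omega,\infty)},\qquad 1_{(-\omega,\infty)}\le\chi_\omega^+\le1_{(-2\omega,\infty)}. \tag{13}$$
The corresponding weights are admissible, and $w_n^-\le G1_{\{\tau>n\}}\le w_n^+$. Taking $\omega=1/2$ gives (a).

The difference $w_n^+-w_n^-$ is largest when $G=1$. Therefore
$$\kappa(V_{w^+}-V_{w^-})=\lim n^{p/2}E(w_n^+-w_n^-)\le\overline V(x+2\omega v)-\overline V(x-2\omega v).$$
At a regular point this tends to $0$ with $\omega$. This proves (b), and shows that $V_{w^\pm}\to V_G(x)$. Part (c) follows from $V_{w^-}\le V_G(x)\le V_{w^+}$ with $\omega=1/2$. ∎

## 5. A Fourier estimate

From now on $x$ and $M$ are fixed, and $O(n^{-\infty})$ denotes a negligible term. Let $\Gamma^\perp=\{t:t\cdot\Gamma\subset2\pi\mathbb Z\}$.

**Lemma 10.** The group $\Gamma^\perp$ is discrete. Let $\Theta$ be compact with $\Theta\cap\Gamma^\perp=\{0\}$. There are $c,C>0$ such that the following holds, uniformly over integer intervals $J\subset[n/4,n]$ with $|J|\ge n^{2/3}$, over $t\in\Theta$, and over random variables $0\le F\le1$:
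$$|E[Fe^{it\cdot Z_n}]|\le e^{-c|J||t|^2}EF+\|F-E_{J^c}F\|_1+O(n^{-\infty}), \tag{14}$$
$$\sup_zE[F;|Z_n-z|\le1]\le C|J|^{-d/2}EF+C\|F-E_{J^c}F\|_1+O(n^{-\infty}). \tag{15}$$

*Proof.* Let $\psi_\ell(t)=E\cos(t\cdot\Delta_{[1,\ell]})$. For any random vector $Y$,
$$E\cos\big(t\cdot(Y(\varepsilon)-Y(\varepsilon^I))\big)=E|E_{I^c}e^{it\cdot Y}|^2. \tag{16}$$
Apply this to $Y=\sum_{|k|\le N}\xi_k$ and let $N\to\infty$. Jensen's inequality shows that $\psi_\ell$ is non-negative and non-increasing in $\ell$.

By definition, $\psi_1(t)<1$ for $t\notin\Gamma^\perp$. Resampling one coordinate at a time shows that $\Delta_I\in\Gamma$ almost surely. Hence $\psi_\ell=1$ on $\Gamma^\perp$.

By (H1), $\Delta_{[1,\ell]}-(S_\ell(\varepsilon)-S_\ell(\varepsilon'))$ is bounded in $L^q$. Thus $\|\Delta_{[1,\ell]}\|_q\le C\sqrt\ell$, and $E(t\cdot\Delta_{[1,\ell]})^2\ge\ell|t|^2$ for $\ell\ge\ell_0$. Since $\cos a\le1-a^2/2+|a|^{q\wedge3}$, there is $c_0>0$ such that
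$$\psi_\ell(t)\le1-\ell|t|^2/4\qquad(\ell\ge\ell_0,\ \ell|t|^2\le c_0).$$
In particular $\Gamma^\perp$ is discrete, so $\Gamma$ spans $\mathbb R^d$.

For small $t$, use monotonicity with $\ell=\min(m,\lfloor c_0/|t|^2\rfloor)$. For the other $t\in\Theta$, use $\psi_m\le\psi_1$ and compactness. We get
$$\psi_m(t)\le1-c\min(1,m|t|^2)\qquad(t\in\Theta,\ m\ge\ell_0). \tag{17}$$

Now take $m=\lfloor\sqrt n\rfloor$ and put $\tilde\xi_k=E_{[k-m,k+m]}\xi_k$. Up to a negligible $L^1$ error, $Z_n$ equals
$$\tilde Z=E_{\le n/5}Z_{\lfloor n/8\rfloor}+\sum_{n/8<k\le n}\tilde\xi_k.$$
Choose $\nu=\lfloor|J|/(5m)\rfloor$ intervals $I_j$ of length $m$ whose $2m$-neighbourhoods are disjoint and contained in $J$. Let $Y_j$ be the sum of the $\tilde\xi_k$ with $\operatorname{dist}(k,I_j)\le m$. It depends only on the coordinates in the $j$-th neighbourhood. The remainder $\tilde Z-\sum Y_j$ does not depend on the coordinates in $I=\bigcup I_j$. Therefore
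$$|E_{I^c}e^{it\cdot\tilde Z}|=\prod_j|E_{I_j^c}e^{it\cdot Y_j}|.$$

The factors are i.i.d. and independent of the coordinates outside $J$. Also $Y_1(\varepsilon)-Y_1(\varepsilon^{I_1})$ differs negligibly from $\Delta_{I_1}$ in $L^1$. By Cauchy–Schwarz, (16) and (17), almost surely
$$|E_{J^c}e^{it\cdot\tilde Z}|\le\psi_m(t)^{\nu/2}+O(n^{-\infty})\le e^{-c|J||t|^2}+O(n^{-\infty}),$$
with deterministic error terms. This proves (14).

For (15), let $\Theta$ be a small ball. Apply Esseen's inequality $\sup_z\mu(\overline B(z,1))\le C\int_\Theta|\hat\mu|$ to the measure $\mu=E[F;Z_n\in\cdot\,]$. ∎

## 6. Proof of Theorem 2

Say that $F_n$ is *carried by* $I_n\subset\mathbb Z$ if $\|F_n-E_{I_n}F_n\|_1$ is negligible. We use three rules, which follow from (H1), (H2), (9) and (10).

* Uniformly in $k\le n$, the variables $w_k$ and $Z_k$ are carried by $(-\infty,k+n^{1/3}]$. Uniformly in $k\ge n/8$, the variables $\xi_k$, $\zeta_k$ and $G_k$ are carried by $[k-n^{1/3},k+n^{1/3}]$.
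* A uniformly Lipschitz function of $O(n)$ variables, all uniformly carried by $I_n$, is carried by $I_n$.
* For a fixed number of bounded variables carried by disjoint sets, the expectation of the product factorises up to a negligible error.

We first prove (2), and then give the changes needed for (3)–(5).

### Set-up

Fix $\alpha\in(0,1/4)$, and put $b=(1-\alpha)/2$ and $\ell=\lfloor bn\rfloor$. Let $w$ be an admissible weight for $Z$ with $w_0=1$. Let $\chi$ be Lipschitz, and let
$$w_k^*(y)=G\,\chi\big(\min_{1\le j\le k}g(y+S_j^*)\big)$$
be the corresponding weight for the reversed walk. Denote the limits from Proposition 9 by $V_w$ and $V_\chi^*(y)$.

Let $\varphi\ge0$ be Lipschitz with compact support, and let $f$ be Lipschitz with $0\le f\le1$. Define
$$\Phi_n(y)=\varphi(y)\,\big(w_\ell^*(y)\circ\theta^n\big),\qquad \mathcal I_n(f)=E\big[w_\ell\, f(Z_\ell/\sqrt n)\,\Phi_n(Z_n)\big].$$
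This expression ignores the killing between times $\ell$ and $n-\ell$.

Take $L=2+\sup\{|y|:\varphi(y)\neq0\}$, and set
$$W_n=w_{\lfloor n/5\rfloor}\;\chi\Big(\min_{1\le j\le n/5}g(Lv+S_j^*\circ\theta^n)\Big).$$
The second factor equals $1$ unless $\Phi_n\equiv0$. Hence the supremum and the Lipschitz constant of $w_\ell\Phi_n$ are at most $CW_n$.

The two factors of $W_n$ are carried by $(-\infty,n/4)$ and $(3n/4,\infty)$. Each has mean $O(n^{-p/2})$, by Proposition 9. So if $F_n\in[0,1]$ is carried by $[n/4,3n/4]$, then
$$E[W_nF_n]\le Cn^{-p}EF_n+O(n^{-\infty}), \tag{18}$$
with $C$ independent of $\alpha$.

### Step 1: the main term

Let $h_b(z)=b^{-(p+d)/2}h(z/\sqrt b)$, and let $\mathfrak n_\alpha$ be the density of $B_\alpha$. We show that
$$n^{p+d/2}\mathcal I_n(f)\to V_w\int\varphi V_\chi^*\,dy\ \iint f(z)h_b(z)\,\mathfrak n_\alpha(z-z')\,h_b(z')\,dz\,dz'. \tag{19}$$

Take a Schwartz function $\vartheta(z)=(2\pi)^{-d}\int\hat\vartheta(t)e^{it\cdot z}dt$, with $\hat\vartheta$ compactly supported and $\hat\vartheta(0)=1$. For $a\ge1$ put $\vartheta_a(z)=a^d\vartheta(az)$. Then
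$$w_\ell\,|\Phi_n-\Phi_n*\vartheta_a|(z)\le Ca^{-1}(1+|z|)^{-d-1}W_n.$$
Apply (15) with $F=W_n$ and $J=[n/4,3n/4]$, and sum over a grid of unit balls covering $\mathbb R^d$. This shows that replacing $\Phi_n$ by $\Phi_n*\vartheta_a$ changes $\mathcal I_n(f)$ by $O(a^{-1}n^{-p-d/2})$. It therefore suffices to prove (19) after this replacement, for each fixed $a$.

By Fourier inversion, the modified expression is
$$(2\pi)^{-d}n^{-d/2}\iint\varphi(y)\,\hat\vartheta\Big(\frac t{a\sqrt n}\Big)\Psi_n(t,y)\,dt\,dy,$$
where
$$\Psi_n(t,y)=E\Big[w_\ell f(Z_\ell/\sqrt n)\,\big(w_\ell^*(y)\circ\theta^n\big)\,e^{it\cdot(Z_n-y)/\sqrt n}\Big].$$
Let $J$ be the middle third of $[\ell,n-\ell]$. The factor in front of the exponential is carried by $J^c$, uniformly in $y$. Since $\Gamma^\perp=\{0\}$, (14) and (18) give
$$|\Psi_n(t,y)|\le Cn^{-p}e^{-c\alpha|t|^2}+O(n^{-\infty}) \tag{20}$$
uniformly on the domain of integration. That domain has volume $O(n^{d/2})$, so the last term can be ignored.

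Now fix $t$ and $y$, and put $m=\lfloor\sqrt n\rfloor$. Write
$$Z_n-y=Z_\ell+(S_{n-\ell-m}-S_{\ell+m})-(y+S_\ell^*\circ\theta^n)+D_n .$$
Up to a negligible $L^q$ error, $D_n$ is the sum of the $2m$ omitted terms $\xi_k$. It is thus carried by $[n/4,3n/4]$, and $\|D_n\|_q=O(n^{1/4})$. By (18) with $F_n=\min(1,|t||D_n|/\sqrt n)$, dropping $D_n$ changes $\Psi_n$ by $o(n^{-p})$.

What remains is a product of three bounded variables carried by disjoint intervals. Apply Proposition 9 to the outer two, and the central limit theorem from Lemma 6 to the middle one. We get
$$n^p\Psi_n(t,y)\to V_wV_\chi^*(y)\Big(\int f(z)h_b(z)e^{it\cdot z}dz\Big)e^{-\alpha|t|^2/2}\Big(\int h_b(z')e^{-it\cdot z'}dz'\Big).$$
Dominated convergence, justified by (20), gives (19).

### Step 2: killing in the middle

Let $f_\eta=\min(1,(g/\eta-1)^+)$, which vanishes on $\{g\le\eta\}$. Let $\mathcal K_n$ be the contribution to $\mathcal I_n(f_\eta)$ of the event that $Z_k\notin K$ for some $\ell<k<n-\ell$. We show that
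$$\limsup n^{p+d/2}\mathcal K_n\le C\alpha^{-d/2}e^{-c\eta^2/\alpha}. \tag{21}$$

A contributing path moves by at least $\eta\sqrt n$ during $[\ell,n-\ell]$. So its oscillation on one of the two halves of this interval is at least $\eta\sqrt n/2$.

Fix one half. Let $F_n\in[0,1]$ be a Lipschitz function of the oscillation of $Z/\sqrt n$ on that half, equal to $1$ above $\eta/2$ and to $0$ below $\eta/4$. Lemma 6 gives $\limsup EF_n\le Ce^{-c\eta^2/\alpha}$.

Let $J$ be the middle third of the *other* half. Then $W_nF_n$ is carried by $J^c$. By (15) and (18),
$$E[W_nF_n;Z_n\in\operatorname{supp}\varphi]\le C(\alpha n)^{-d/2}n^{-p}EF_n+O(n^{-\infty}).$$
Summing over the two halves proves (21).

### Step 3: proof of (2)

Let $\varphi$ be as in the theorem. We may assume $\varphi\ge0$. Choose compactly supported Lipschitz functions with $0\le\varphi^-\le\varphi1_K\le\varphi^+$. Choose admissible weights with $w_k^-\le1_{\{\tau>k\}}\le w_k^+$, as in the proof of Theorem 1. Define $\mathcal I_n^\pm$ using $\varphi^\pm$, $w^\pm$ and the functions $\chi_\omega^\pm$ from (13).

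Outside an event of negligible probability, $|Z_{n-j}-Z_n-S_j^*\circ\theta^n|\le\omega$ for all $j\le\ell$. Hence
$$\mathcal I_n^-(f_\eta)-\mathcal K_n^--O(n^{-\infty})\le E[G_n\varphi(Z_n);\tau>n]\le\mathcal I_n^+(1)+O(n^{-\infty}).$$
Multiply by $n^{p+d/2}$. Let $n\to\infty$, then $\alpha\to0$, then $\eta\to0$. The bound (21) tends to zero. On both sides, the double integral in (19) tends to
$$\int h_{1/2}^2=c_K^2\,2^{2p+d}\int u(z)^2e^{-2|z|^2}dz=c_K.$$

Finally, tighten the approximations. Since $x$ is regular, $V_{w^\pm}\to V(x)$. For almost every $y$, we have $V^*_{\chi_\omega^\pm}(y)\to V_G^*(y)$ as $\omega\to0$. These functions are bounded by $C(1+|y|)^p$ uniformly in $\omega$, by Theorem 1(a) at the point $y+v$. Since $\varphi1_K$ is Riemann integrable, we can let $\varphi^\pm\to\varphi1_K$ in $L^1$, with uniformly bounded supports. This proves (2).

### Step 4: proof of (4)

We have $\Gamma\subset\Lambda$, and $\Gamma$ spans $\mathbb R^d$ by Lemma 10. So $\Gamma$ is a full-rank lattice.

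Use $\chi=1_{(0,\infty)}$ for both walks, which is now admissible, and take $\varphi=1_{\{y\}}$. Outside an event of negligible probability, $\zeta_k=\xi_k$ for all $k\ge n/2$. Then the time reversal in Step 3 is exact.

Let $\Theta$ be the closed Voronoi cell of $\Gamma^\perp$. On $\{Z_n\in y+\Gamma\}$,
$$1_{\{Z_n=y\}}=|\Gamma|(2\pi)^{-d}\int_\Theta e^{it\cdot(Z_n-y)}dt .$$
Both sides always have modulus at most $1$. Therefore
$$\mathcal I_n(f)=|\Gamma|(2\pi)^{-d}n^{-d/2}\int_{\sqrt n\,\Theta}\Psi_n(t,y)\,dt+O(e_n(y)).$$
This identity replaces the convolution in Step 1. Since $\Theta\cap\Gamma^\perp=\{0\}$, the bound (20) holds. The limit of $\Psi_n$, Step 2, and the limits in $\alpha$ and $\eta$ are unchanged. This proves (4).

### Step 5: proof of (3) and (5)

Repeat the argument without the reversed block. Take
$$\ell=\lfloor(1-\alpha)n\rfloor,\qquad \Phi_n=G_n\varphi(\cdot-y),\qquad W_n=w_{\lfloor n/5\rfloor},$$
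and let the middle block be $[\ell,n]$. Then (18) holds with $n^{-p/2}$ in place of $n^{-p}$, for $F_n$ carried by $[n/4,\infty)$.

In Step 1 the third factor is now just $G_n$. The point $y$ enters the Fourier integral only through $e^{-it\cdot y/\sqrt n}$, which has modulus one. So, uniformly in $y$,
$$n^{(p+d)/2}\mathcal I_n(f)=V_wE[G]\,\big((fh_{1-\alpha})*\mathfrak n_\alpha\big)(y/\sqrt n)\int\varphi+o(1).$$
The bound (21), now with the factor $n^{(p+d)/2}$, is uniform in $y$ because (15) is uniform in $z$.

The convolution tends uniformly to $fh$ as $\alpha\to0$. Also $f_\eta h\to h$ uniformly as $\eta\to0$, because $h$ is continuous and vanishes outside $K$ and at infinity. Approximating $\varphi$ and $1_{\{\tau>\ell\}}$ from above and below, as in Step 3, gives (3). The inversion formula of Step 4 gives (5). ∎

## 7. Applications

### Proof of Corollary 3

**(a)** Take $\varepsilon_k=(A_k,b_k)$. By submultiplicativity, the $L^q$ norm of $A_n\cdots A_1$ decays exponentially. So the centred stationary solution
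$$\xi_k=b_k+A_kb_{k-1}+A_kA_{k-1}b_{k-2}+\cdots$$
satisfies (H1). Since $X_n-\xi_n=A_n\cdots A_1(X_0-\xi_0)$, (H2) holds with $M=C(1+|X_0|)$.

For $d=1$,
$$\Delta_{\{0\}}=(1+A_1+A_2A_1+\cdots)\big(\xi_0(\varepsilon)-\xi_0(\varepsilon^{\{0\}})\big).$$
The two factors are independent. The second is not almost surely zero, because $\Gamma$ spans $\mathbb R$. If $P(A_1=0)=0$, the first is either constant or atomless, by Grincevičius's theorem [AIR, Theorem 1.3]. A constant value $c$ would satisfy $c=1+A_1c$, which forces $A_1$ to be constant. So under the stated conditions, the law of $\Delta_{\{0\}}$ is not concentrated on a countable set. Hence $\Gamma=\mathbb R$.

**(b)** Take $\varepsilon_k=A_k$. We use three classical facts [BQ, Chapters 13, 15 and 17].

1. For flags $a,a'$, we have $E\operatorname{dist}(A_n\cdots A_1a,\,A_n\cdots A_1a')\le Ce^{-cn}$.
2. The limiting covariance is invertible.
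3. For $t\ne0$, the operator $P_tF(a)=E[e^{it\cdot\sigma(A_1,a)}F(A_1a)]$ has spectral radius less than $1$ on Hölder functions of small exponent.

By fact 1, the limit $\bar X_k=\lim_mA_k\cdots A_{k-m}a$ exists. Put $\xi_k=\sigma(A_k,\bar X_{k-1})-\lambda$. The function $\sigma(A,\cdot)$ is bounded by $C\log\|A\|$ and has Lipschitz constant at most $C\|A\|^C$. By interpolation, for some $s'>0$,
$$|\sigma(A,a)-\sigma(A,a')|\le C\|A\|^{s/q}\operatorname{dist}(a,a')^{s'}.$$
Together with facts 1 and 2, this gives (H1) and (H2) for every $q$.

Suppose that $t\in\Gamma^\perp\setminus\{0\}$, and let $I=(k,n-k]$. By (H1) and (H2), the $L^1$ distance between $Z_n(\varepsilon)-Z_n(\varepsilon^I)$ and $\Delta_I\in\Gamma$ tends to $0$ as $k\to\infty$, uniformly in $n>2k$. So by (16), for some fixed $k$ and all $n>2k$,
$$E|E_{I^c}e^{it\cdot Z_n}|^2\ge1/2.$$
On the other hand, $|E_{I^c}e^{it\cdot Z_n}|\le\|P_t^{n-2k}F\|_\infty\le1$, where $F=e^{it\cdot\sigma(A_n\cdots A_{n-k+1},\,\cdot)}$. This $F$ is a random smooth function whose law does not depend on $n$. Fact 3 and dominated convergence give a contradiction. Hence $\Gamma=\mathbb R^d$.

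**(c)** Let $\varepsilon_k$ consist of independent draws of (next state, step), one for each possible current state. The chain is finite, irreducible and aperiodic. So the trajectories from all states coalesce within $m$ steps, except with probability $Ce^{-cm}$. This defines a stationary chain $\bar X_k$ as a function of $(\varepsilon_i)_{i\le k}$, with $P(X_k\ne\bar X_k)\le Ce^{-ck}$. Let $\xi_k$ be the step that $\varepsilon_k$ assigns to $\bar X_{k-1}$. Since $\varepsilon_k$ is independent of the past, (H1) and (H2) follow.

**Harmonicity.** For an initial state $a$, let $U_n(a,x)=E_a[u(Z_n);\tau>n]$. The Markov property gives $U_{n+1}(a,x)=E_a[U_n(X_1,Z_1);\tau>1]$. Theorem 1(a) supplies an integrable majorant, since $M$ is bounded in (b) and (c), and is linear in the state in (a). Letting $n\to\infty$ gives
$$V(a,x)=E_a[V(X_1,Z_1);\tau>1].\qquad ∎$$

### Proof of Corollary 4

We use the bijections of [FNS]. All walks below stay in $\mathbb N^2$, at points whose two coordinates have the same parity. Such a point is called even or odd accordingly. Write SE for the step $(1,-1)$.

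**Model P.** The steps are SE and the face-steps $(-i,j)$ with $i,j\ge0$ and $i+j$ even. A face-step must have $j\ge1$ from an even point, and $i\ge1$ from an odd point. Then $p_n$ counts the $n$-step walks from $(0,0)$ to the horizontal axis. Equivalently, it counts the $(n+1)$-step walks from $(0,0)$ to $(1,1)$ whose last step has ordinate $1$.

**Model S.** For $k,l\ge0$, there are the following face-steps, each of weight $\binom{k+l}{k}$:

* $(-2k-2,\,2l+2)$ from any point;
* $(-2k-1,\,2l+3)$ from an even point;
* $(-2k-3,\,2l+1)$ from an odd point.

An aggregated step is SE followed by any number of face-steps. For $n\ge4$ we have $s_n=s_n'+2s_{n-1}'+s_{n-2}'$, where $s_n'$ is the weighted number of walks from $(0,2)$ to $(1,1)$ with $n+1$ aggregated steps. Face-steps move left and up. So the quadrant constraint says exactly that the aggregated walk has abscissa $\ge0$ and ordinate $\ge1$.

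In both models the constraint is thus a translated open quadrant.

**Tilting.** For a step $(a,b)$, put $A=(a-b)/2$ and $D=(a+b)/2$. Multiply the weight of the step by $z^{-A}$. From either parity, the total weight is
$$\text{P: }\ \frac1z+\frac{2z}{(1-z)^2}=\frac92\ \text{ at }z=\frac13,\qquad\quad \text{S: }\ \frac1z\Big(1-\frac{2z^2}{1-2z}\Big)^{-1}=\frac{16}3\ \text{ at }z=\frac14 .$$
After normalisation we obtain two-state Markov additive processes whose steps have all moments. Counts with fixed endpoints equal a constant times $(9/2)^n$, respectively $(16/3)^n$, times the corresponding probabilities.

**Covariance.** Let $s,s'\in\{\pm1\}$ be the states before and after a step, with $+1$ for even. Both models have the symmetry $(A,D,s,s')\mapsto(A,-D,-s,-s')$. So $D$ has zero drift, and the limiting covariance between $A$ and $D$ is zero. The successive values of $A$ are i.i.d.

In model P, $P(A=1)=2/3$ and $P(A=-m)=\frac49m3^{-m}$. Hence $EA=0$ and $\sigma_A^2=5/2$. From an even point, given $A=-m$, we have $D=j-m$ with $j$ uniform on $\{1,\dots,2m\}$. It follows that
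$$P(s'\ne s)=\tfrac56,\qquad E[D\mid s]=\tfrac s6,\qquad E[D^2\mid s]=\tfrac23,\qquad E[D1_{\{s'\ne s\}}\mid s]=0.$$
So $D+(s'-s)/10$ is a martingale difference, and the limiting variance is $\sigma_D^2=\frac23+\frac1{30}=\frac7{10}$.

In model S, the number of face-steps equals $j$ with probability $\frac34 4^{-j}$. It has mean $1/3$ and variance $4/9$. For each face-step, $m=k+l$ has law $2^{-m-1}$, with mean $1$ and variance $2$. Given $m$, the index $l$ is binomial$(m,1/2)$. Independently, the face-step changes the parity with probability $1/2$. Summing over the face-steps,
$$A=1-\sum(m+2),\qquad D=\sum(l-k)-\frac{s+s'}2.$$
Hence $EA=0$ and $\sigma_A^2=\frac23+4=\frac{14}3$. The sum $\sum(l-k)$ is centred given the chain of states and has variance $1/3$. Since $E[s'\mid s]=-3s/4$, the other term has limiting variance $\frac{1-3/4}{1+3/4}=\frac17$. So $\sigma_D^2=10/21$.

The limiting correlation of the two coordinates is $(\sigma_D^2-\sigma_A^2)/(\sigma_D^2+\sigma_A^2)$. It equals $-9/16$ in model P and $-22/27$ in model S. A correlation $-c$ turns the quadrant, after normalisation, into a wedge of angle $\arccos c$. Therefore $p=\pi/\arccos(9/16)$ and $p=\pi/\arccos(22/27)$ respectively.

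**Periodicity.** Paths with the same initial and final states have displacements that agree modulo $(2\mathbb Z)^2$. By coalescence, $\Gamma\subset(2\mathbb Z)^2$.

Conversely, the difference of two steps with the same initial and final states is an atom of $\Delta_{\{0\}}$. In model P take $(0,2)$, $(0,4)$ and $(-2,2)$. In model S take the aggregated steps $(1,-1)$, $(-1,1)$ and $(-3,1)$. In both cases we get $\Gamma=(2\mathbb Z)^2$.

Let $G$ be the indicator that $\bar X_0$ is odd and, in model P, that $\xi_0$ has ordinate $1$. For $y=(1,1)$, the term $e_n(y)\le P(X_n\ne\bar X_n)$ is exponentially small. So is the error made by imposing the terminal condition on the stationary chain. Formula (4) now gives the stated asymptotics for $p_n$ and $s_n'$, with constants that are a priori only non-negative.

**Positivity.** Apply (4) to walks from $(2L,2L)$ to itself, with $G$ the indicator that $\bar X_0$ is even. For large $L$, the constant is positive by Theorem 1(c). It remains to connect this point to the required endpoints by fixed paths.

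* In model P, start with $(0,4L)$ and $2L$ SE steps. Finish with $2L$ SE steps, which reach the horizontal axis.
* In model S, start with SE, SE, $(-1,4L-1)$ and $2L-1$ SE steps. Finish with $2L-1$ SE steps, $(1-4L,1)$ and SE.

Concatenation shows that both constants are positive. The formula for $s_n$ follows from $s_n=s_n'+2s_{n-1}'+s_{n-2}'$. ∎
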